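\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Vc}{\mathcal V}
\newcommand{\HS}{{\operatorname{HS}}}
\newcommand{\per}{{\operatorname{per}}}
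\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Gaussian Schr\"odinger operators are at most diffusive]{Gaussian random Schr\"odinger operators are at most diffusive at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quantum waves travel ballistically in periodic media, while disorder is expected to make them diffuse or localize. We prove the upper bound in this prediction for continuum Schr\"odinger operators with a short-range stationary Gaussian potential in dimensions two and three, under a mild lower bound on the spectral density of the potential. At every nonzero coupling and in every bounded energy window, the mean square displacement grows at most linearly for all times, and the conductivity is bounded. The proof uses no perturbative expansion. We show that a transport energy can hardly decrease when absorption is added inside rare resonant cavities, and we iterate until the absorption is of order one. Local perturbations have infinite rank in the continuum; we handle this through an approximate superharmonicity with respect to the finest components of the field.
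\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Let $V$ be a stationary Gaussian field on $\R^d$ with short-range correlations, let $V_\per$ be a bounded periodic potential, possibly zero, and set
\[H_\lambda:=-\triangle+V_\per+\lambda V.\]
This paper is about the rate at which the wave $u^t=e^{-itH_\lambda}u^\circ$ spreads as $t\uparrow\infty$ at a \emph{fixed} coupling $\lambda\ne0$. We measure it by the mean square displacement $\E\|xu^t\|_{L^2}^2$.

In ordered media the motion is ballistic. The displacement grows like $t^2$ when $\lambda=0$~\cite{AK}, and also for certain quasiperiodic potentials and initial data~\cite{KLSS}; see also~\cite{DGS}. No bounded potential produces a faster growth~\cite{RS}.

Disorder should change the exponent. The picture that goes back to Anderson~\cite{An} has a localized regime, where the displacement stays bounded, and for $d\ge3$ a diffusive regime, where it grows like $t$. The lattice version of the latter claim is Problem~3 in Simon's list~\cite{Si1}. The prediction thus has two halves: an upper bound $O(t)$, expected at all couplings and energies, and a lower bound, expected only in the metallic regime.

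For the continuum model, the available results concern either localization or times that are finite in terms of $\lambda$. Localization holds at very negative energies~\cite{FLM}. As $\lambda\downarrow0$, a linear Boltzmann equation governs times $t\sim\lambda^{-2}$~\cite{Sp,EY}, and diffusion has been derived up to times $\lambda^{-2-\kappa}$ for a small $\kappa>0$~\cite{ESY,He}. Aiming at longer times, Duerinckx and Shirley~\cite{DS} reformulated the dynamics as a spectral problem on the probability space, and obtained from it the decay of the averaged wave on the kinetic timescale. On the lattice, Black, Drogin, and Hern\'andez~\cite{BDH} reach longer polynomial times. Two recent preprints of OpenAI treat the lattice model with uniform disorder at fixed coupling: they give absolutely continuous spectrum at weak disorder for $d\ge3$~\cite{OA1} and pure point spectrum for $d=2$~\cite{OA2}, and state no transport bound. As far as we know, not even the bound $o(t^2)$ was available for the continuum model in dimension $d\ge2$ outside the localized regime.

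We prove the first half of the prediction, with the sharp exponent, for all times and all couplings.

\subsection{Summary of the approach and results}
Add to the operator an absorbing potential $-i\Gamma(x)$ with $\Gamma>0$, and let $G$ be the resolvent at a real energy. The central quantity is the \emph{transport energy}
\[\Ec=\iint\Gamma(x)\,\Gamma(y)\,|G(x,y)|^2\,|x-y|^2\,dx\,dy,\]
taken per unit volume. For $\Gamma\equiv\eta$ it is the conductivity at time $1/\eta$, and a bound that is uniform as $\eta\downarrow0$ gives the diffusive estimate. For $\Gamma\simeq1$ it is trivially bounded. We therefore try to increase $\Gamma$ without decreasing $\Ec$.

This cannot be done by raising $\Gamma$ everywhere, since absorption is itself a source of resistance. It can be done inside a narrow resonance. Averaged over its random detuning, a resonator already scatters like an absorber that re-emits what it receives, and replacing it by such an absorber only removes interference. The Gaussian field contains rare cavities enclosed by high barriers, and we put almost all the new absorption there. One step takes the minimal absorption from $\eta$ to $\exp(-(\log\log\frac1\eta)^C)$ and changes the energy by a factor $1+O(1/\log\frac1\eta)$ at worst, cf.~Proposition~\ref{prop:step}. These losses are summable along the iteration.

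The absorbers are B\"uttiker's voltage probes~\cite{Bu}, whose relation to phase averaging is discussed in~\cite{FSPB}. The closest mathematical work is~\cite{OA2}. The transport energy, the sign that time-reversal symmetry gives to its variation under a rank-one perturbation, and the use of a hierarchy of rare resonant cells all appear there on the lattice. No result of~\cite{OA2} is used below. Three further ingredients are needed in the continuum.
\begin{enumerate}[$\bullet$]
\item Local potentials have infinite rank, and the sign is then lost. It survives as soon as the factor that carries the wave to distant points is close to rank one. For a very small bump this follows from elliptic regularity, whatever the resonances, cf.~Section~\ref{sec:mono}. An integration by parts then gives a differential inequality directly under the Gaussian law.
\item Waves arriving from far away might reach a cavity only as evanescent tails. We exclude this on average by a pigeonhole argument over concentric balls, cf.~Section~\ref{sec:far}. It rests on spectral averaging in the spirit of~\cite{CH,AENSS}.
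\item The cavity must couple to these waves with a loss much smaller than its tunneling factor. This follows from Cartan's lemma (used for Wegner estimates in~\cite{Bo}) and the positivity of the Green function inside a barrier, cf.~Section~\ref{sec:cavity}.
\end{enumerate}

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item Constants $C,c>0$, and those implicit in $\lesssim$ and $\simeq$, may change from line to line. They depend only on $d$, $\lambda$, $V_\per$, the law of $V$, and the energy bound $E_0$.
\item We write $B_r(x)$ for balls, $B_r:=B_r(0)$, and $Q:=[0,1)^d$.
\item For an operator $T$, we denote by $\|T\|$, $\|T\|_\HS$, $\|T\|_{\mathfrak S_4}$ its operator, Hilbert--Schmidt, and Schatten norms, by $T^\top$ its transpose, and we set $\Im T:=\frac1{2i}(T-T^*)$.
\item For a function $\Psi$ with values in a Hilbert space, $\|\Psi\|_B^2:=\int_B\|\Psi(x)\|^2dx$.
\end{enumerate}

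\section{Main results}

\subsection{Framework}
Let $d\in\{2,3\}$, let $V_\per\in L^\infty(\R^d;\R)$ be $\Z^d$-periodic, and let $V$ be a real centered stationary Gaussian field with covariance $\Cc(x):=\E[V(x)V(0)]$. We assume that $\Cc$ is Lipschitz and compactly supported, and that for some $A\ge1$ and $c>0$,
\begin{equation}\label{eq:H}
\widehat\Cc(k)\,\ge\,c\,\exp\big(-\log^A(2+|k|)\big)\qquad\text{for all }k\in\R^d.
\end{equation}
Any polynomial lower bound implies~\eqref{eq:H}. There are also examples in $C^\infty_c$, the class considered in~\cite{DS}: take $\Cc=\sum_{n\ge0}e^{-n^2}\phi(2^n\cdot)$, where $\phi\in C_c^\infty$ is real and even, $\widehat\phi\ge0$, and $\widehat\phi>0$ on the closed unit ball. Realizations of $V$ are continuous and grow at most logarithmically, so $H_\lambda$ is almost surely essentially self-adjoint on $C_c^\infty(\R^d)$~\cite{FL}.

\subsection{Diffusive upper bound}
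As usual for transport moments in the continuum, we restrict to a bounded energy window.

\begin{theor}[Transport is at most diffusive]\label{th:main}
Let $\lambda\ne0$. For every $f\in C^\infty_c(\R)$ and every Schwartz function $u^\circ$, there is a constant $C_{f,u^\circ}$ such that for all $t\in\R$,
\[\E\int_{\R^d}|x|^2\,\big|\big(e^{-itH_\lambda}f(H_\lambda)u^\circ\big)(x)\big|^2dx\,\le\,C_{f,u^\circ}\,(1+|t|).\]
\end{theor}

The next statement needs neither an energy cutoff nor any decay of the data.

\begin{cor}[Tightness under diffusive scaling]\label{cor:tight}
Let $\lambda\ne0$. For every $u^\circ\in L^2(\R^d)$,
\[\lim_{R\uparrow\infty}\ \sup_{t\ge1}\ \E\int_{|x|\ge R\sqrt t}\big|\big(e^{-itH_\lambda}u^\circ\big)(x)\big|^2dx\,=\,0.\]
\end{cor}

\subsection{Bounded conductivity}
Both results come from an estimate at each fixed energy. It bounds the regularized Kubo conductivity, in the form used in~\cite{FS}.

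\begin{theor}[Bounded conductivity]\label{th:cond}
Let $\lambda\ne0$ and $E_0<\infty$. Then
\[\sup_{|E|\le E_0}\ \sup_{0<\eta\le1}\ \eta^2\,\E\int_Q\int_{\R^d}|x-y|^2\,\big|(H_\lambda-E-i\eta)^{-1}(x,y)\big|^2dx\,dy\,<\,\infty.\]
\end{theor}

\begin{rems}\mbox{}
\begin{enumerate}[(a)]
\item We prove no lower bound. Positivity of the diffusion constant for $d=3$ is not addressed, nor are the resonance conjectures of~\cite{DS}.
\item The constants are far larger than the order $\lambda^{-2}$ predicted at weak coupling.
\item The restriction $d\le3$ ensures that resolvents are locally Hilbert--Schmidt.
\end{enumerate}
\end{rems}

\section{Absorbing potentials and reduction to a single step}

In this section we deduce the main results from Proposition~\ref{prop:step} and fix the setting for its proof. Throughout, $|E|\le E_0$.

\subsection{Transport energy}
We work on the torus $\T:=\R^d/N\Z^d$, with $N$ a large integer. From now on, $V$ denotes the total potential on $\T$, that is, the Gaussian field with mean $V_\per$ whose covariance is the periodization of $\lambda^2\Cc$. The position variable is replaced by
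\[\mu(x):=\tfrac N{2\pi}\big(\cos\tfrac{2\pi x_n}N,\sin\tfrac{2\pi x_n}N\big)_{1\le n\le d}\in\R^{2d}.\]
Then $|\mu(x)-\mu(y)|$ is translation invariant and comparable to the distance on $\T$, and $|\nabla\mu|+|\triangle\mu|\lesssim1$.

Call a bounded complex function $U$ \emph{passive} if $\Gamma_U:=-\Im U$ has a positive lower bound. The resolvent $G=G[U]:=(-\triangle+U-E)^{-1}$ then satisfies $G^\top=G$, $\|G\|\le1/\inf\Gamma_U$, and the Ward identity
\begin{equation}\label{eq:ward}
\Im G=G^*\Gamma_UG=G\,\Gamma_UG^*,\qquad\text{hence}\qquad\|\Gamma_U^{1/2}G\,\Gamma_U^{1/2}\|\le1.
\end{equation}
The \emph{transport energy} is
\[\Ec(U):=\iint_{\T^2}\Gamma_U(x)\Gamma_U(y)\,|G(x,y)|^2\,|\mu(x)-\mu(y)|^2\,dx\,dy.\]
Crude bounds on these objects are collected in Lemma~\ref{lem:crude}.

\subsection{Decomposition of the Gaussian field}
Fix a smooth $\varphi\ge0$ supported in $B_2$ with $\sum_{z\in\Z^d}\varphi(\cdot-z)=1$ and $|\widehat\varphi(k)|\lesssim e^{-|k|^{1/2}}$, for instance a Gevrey bump convolved with the indicator of a unit cube. For $1/a\in\mathbb N$, we use the two partitions of unity
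\[\varphi_z:=\varphi(\cdot-z),\qquad h_j:=\varphi\big((\cdot-x_j)/a\big),\qquad x_j:=aj,\qquad z,j\in\Z^d,\]
viewed on $\T$.

\begin{lem}[Decomposition]\label{lem:decomp}
There are $\varsigma>0$ and $C$ such that, for $0<\alpha\le\exp(-C\log^A\frac2a)$, the field can be realized as
\begin{equation}\label{eq:decomp}
V=V^\circ+\sum_z(\omega_z+\beta_z)\varphi_z+\alpha\sum_j\xi_jh_j,
\end{equation}
where $\omega_z,\beta_z\sim\mathcal N(0,\varsigma^2)$, $\xi_j\sim\mathcal N(0,1)$, and $V^\circ$ are all independent. The field $V^\circ$ is $\Z^d$-stationary, has a bounded range of dependence, and satisfies $\p[\sup_{B_1(x)}|V^\circ|\ge s]\lesssim e^{-cs^2}$, uniformly in $a,\alpha,N$. The joint law of $(V,\beta)$ does not depend on $a,\alpha$.
\end{lem}

\begin{proof}
On $\R^d$, Poisson summation and the Cauchy--Schwarz inequality give
\[\sum_j|\langle h_j,F\rangle|^2\le\kappa(a)\langle F,\Cc\ast F\rangle,\qquad\kappa(a):=a^d\sup_k\sum_{n\in2\pi\Z^d}\frac{|\widehat\varphi(ak+n)|^2}{\widehat\Cc(k+n/a)},\]
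and~\eqref{eq:H} yields $\kappa(a)\le\exp(C\log^A\frac2a)$. The case $a=1$ covers the family $\varphi_z$. Subtracting from $\lambda^2\Cc$ the covariance of the two sums in~\eqref{eq:decomp} therefore leaves a nonnegative kernel of bounded range. Its periodization is the covariance of $V^\circ$. If $V'$ denotes the sum of the two series, both $V^\circ+V'$ and $V^\circ-V'$ have the law of $V$, so the tail bound for $V^\circ$ follows from that for $V$. The last claim is clear from the covariances.
\end{proof}

\subsection{Proof of the main results}
The absorption will be random, but will depend only on the variables $\beta_z$.

\begin{defin}\label{def:adm}
A random function $\Gamma$ on $\T$ is \emph{local} if $\Gamma(x)$ is a function of $\{\beta_z:|z-x|\le40\}$, covariantly under integer translations. It is \emph{admissible at level $L$} if in addition $e^{-L}\le\Gamma\le e^{-L^{1/3}}$. We set $\Ac(\Gamma):=N^{-d}\,\E\,\Ec(V-i\Gamma)$.
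\end{defin}

\begin{prop}[Increasing the absorption]\label{prop:step}
There is $L_0$ with the following property. If $L\ge L_0$, $N\ge10L^3$, and $\Gamma$ is admissible at level $L$, then there is $\Gamma'$ admissible at level $L':=(\log L)^{150A}$ with
\[\Ac(\Gamma)^{1/2}\le\big(1+\tfrac1L\big)\Ac(\Gamma')^{1/2}+\tfrac1L.\]
\end{prop}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:cond} and of Corollary~\ref{cor:tight}]
Let $H^N:=-\triangle+V$ on $\T$. There are three steps.

\step1 Iteration.\\
Enlarge $L_0$ so that $L'\le L/2$ for $L\ge L_0$. Start from $\Gamma\equiv\eta$, at level $\log\frac1\eta$, and apply Proposition~\ref{prop:step} until the level is below $L_0$. The reciprocals of the levels used sum to at most $2/L_0$. The last absorption lies between $e^{-L_0}$ and $1$, so its energy is bounded by Lemma~\ref{lem:crude}(i). Hence, for $0<\eta\le1$ and $N$ large depending on $\eta$,
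\begin{equation}\label{eq:torus}
\eta^2N^{-d}\,\E\big\|[\mu,(H^N-E-i\eta)^{-1}]\big\|_\HS^2\lesssim1,
\end{equation}
where squared norms are summed over the components of $\mu$.

\step2 From the resolvent to the propagator.\\
Choose $E_0$ with $\operatorname{supp}f\subset[1-E_0,E_0-1]$. Set $\phi_t(s):=e^{-its}f(s)$ and $\eta:=(1+|t|)^{-1}$. For all real $s,s'$,
\[|\phi_t(s)-\phi_t(s')|^2\le C_f\,\eta\int_{-E_0}^{E_0}\Big|\frac1{s-E-i\eta}-\frac1{s'-E-i\eta}\Big|^2dE.\]
Indeed, we may assume $s\in\operatorname{supp}f$. The left side is then at most $C_f\min(1,\eta^{-2}|s-s'|^2)$, and it suffices to integrate over $|E-s|\le\eta$. In an eigenbasis of $H^N$ we have $\|[\mu,\phi(H^N)]\|_\HS^2=\sum_{k,l}|\mu_{kl}|^2|\phi(E_k)-\phi(E_l)|^2$. Thus~\eqref{eq:torus} gives
\begin{equation}\label{eq:torus2}
N^{-d}\,\E\big\|[\mu,\phi_t(H^N)]\big\|_\HS^2\le C_f(1+|t|).
\end{equation}

\step3 Infinite volume.\\
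Identify $\T$ with a cube centered at $0$, and couple the potentials on $\T$ and on $\R^d$ so that they agree on $B_{N/4}$. Since $C_c^\infty$ is a core for $H_\lambda$, the operators $H^N$ converge to $H_\lambda$ in the strong resolvent sense. Hilbert--Schmidt norms are lower semicontinuous under strong convergence. By stationarity and Fatou's lemma, \eqref{eq:torus} gives Theorem~\ref{th:cond}, and~\eqref{eq:torus2} gives
\[\E\|[x,\phi_t(H_\lambda)]\one_{z+Q}\|_\HS^2\le C_f(1+|t|)\qquad\text{for all }z\in\Z^d.\]
Theorem~\ref{th:main} follows by writing $u^\circ=\sum_z\one_{z+Q}u^\circ$ and $x\phi_t(H_\lambda)=[x,\phi_t(H_\lambda)]+\phi_t(H_\lambda)x$. Finally, any $u^\circ\in L^2$ can be approximated in $L^2(\R^d\times\Omega)$ by vectors $f(H_\lambda)u'$ with $u'$ Schwartz. Corollary~\ref{cor:tight} then follows from unitarity and Markov's inequality.
\end{proof}

\subsection{Parameters and truncation}\label{sec:param}
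The rest of the paper proves Proposition~\ref{prop:step}. The level $L$ is always assumed large, and we set
\begin{gather*}
\eta:=e^{-L},\qquad\ell:=\log L,\qquad m:=\ell^3,\qquad a:=1/\lceil e^{\ell^{15}}\rceil,\qquad\alpha:=e^{-\ell^{16A}},\\
\delta:=\alpha L^{-4},\qquad\Lambda:=e^{\ell^{17A}},\qquad\theta:=e^{-\ell^{20A}},\qquad M:=\ell^{60A}.
\end{gather*}
Each term of the list
\[L,\quad e^{\sqrt m},\quad1/a,\quad1/\alpha,\quad\Lambda,\quad1/\theta,\quad e^{\sqrt M},\quad e^M,\quad1/\eta\]
exceeds any fixed power of the preceding one. In particular Lemma~\ref{lem:decomp} applies.

We truncate~\eqref{eq:decomp} as follows. The values of $V^\circ$ and the coefficients $\beta_z$ are clipped to $[-L,L]$, and the variables $\omega_z,\xi_j$ are conditioned to lie in $[-L,L]$. The absorption is not changed. The new field $\widetilde V$ can be coupled to $V$ so that $\E|V(x)-\widetilde V(x)|^4\lesssim e^{-cL^2}$. By Lemma~\ref{lem:crude}(ii), for any local $\Gamma$ with $\eta\le\Gamma\le1$,
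\begin{equation}\label{eq:trunc}
\text{replacing $V$ by $\widetilde V$ changes $\Ac(\Gamma)^{1/2}$ by at most $\eta$.}
\end{equation}

In Sections~\ref{sec:mono}--\ref{sec:concl} we write $V$ for the truncated field, so that $|V|\le4L$, and we set
\begin{equation}\label{eq:standing}
U:=V-i\Gamma,\qquad G:=G[U],\qquad\text{with $\Gamma$ local and }\eta\le\Gamma\le e^{-M}.
\end{equation}
We fix a constant $R_1$ such that the restrictions of $(V^\circ,\omega,\beta,\xi,\Gamma)$ to sets at distance at least $R_1$ are independent.

\section{Approximate monotonicity in the absorption}\label{sec:mono}

We estimate from below the effect of adding absorption on one small bump $h_j$. Define
\[\Vc_j:=\iint h_j(x)\Gamma(y)\,|\mu(y)-\mu(x_j)|^2\,|G(x,y)|^2\,dx\,dy,\qquad\Nc_j:=\iint h_j(x)\Gamma(y)|G(x,y)|^2\,dx\,dy.\]
Let $\Vc_j^\delta$ be defined as $\Vc_j$, with $G$ replaced by $G[U-i\delta h_j]$. Let $\Vc_j^\perp$ be defined as $\Vc_j$, with $G(x,y)$ replaced by its deviation from its $h_j$-weighted average in $x$.

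For $\e\ge0$ and $K:=h_j^{1/2}Gh_j^{1/2}$, the resolvent identity gives
\begin{equation}\label{eq:contr}
G[U-i\e h_j]\,h_j^{1/2}=Gh_j^{1/2}(1-i\e K)^{-1},\qquad\|(1-i\e K)^{-1}\|\le1,
\end{equation}
since $\Im K\ge0$. So extra absorption on the bump can only reduce such weighted norms. In particular, $\Vc_j^\delta\le\Vc_j$.

\begin{lem}[Effect of one absorbing bump]\label{lem:mono}
If $\E_j$ denotes expectation in $\xi_j$,
\[\E_j\Big[\partial_\e\Ec(U-i\e h_j)\big|_{\e=0}\Big]\,\ge\,-C\,\E_j\big[\Vc_j^\delta+L^{-3}\Vc_j+L^5\Vc_j^\perp+\Nc_j\big]-\eta.\]
\end{lem}

\begin{proof}
Subtract a constant from $\mu$ so that $\mu(x_j)=0$. Write $h:=h_j$ and $U=U_0+\alpha\xi_jh$. For $\zeta=v-i\e$ with $\e\ge0$, set
\[G_\zeta:=G[U_0+\zeta h],\qquad S_{n,\zeta}:=\mu_n\Gamma^{1/2}G_\zeta h^{1/2},\qquad\Vc(\zeta):=\sum_n\|S_{n,\zeta}\|_\HS^2,\]
\[\Phi(\zeta):=\iint\Gamma(x)\Gamma(y)|G_\zeta(x,y)|^2|\mu(x)-\mu(y)|^2\,dx\,dy+2\e\,\Vc(\zeta).\]
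This is the transport energy of $U_0+\zeta h$, except that the new absorption is assigned the position $x_j$. Since $|\mu|\lesssim a$ on the support of $h$,
\begin{equation}\label{eq:label}
\partial_\e\Ec(U-i\e h)|_{\e=0}\ge\partial_\e\Phi(\alpha\xi_j-i\e)|_{\e=0}-Ca(\Vc_j+\Nc_j).
\end{equation}

\step1 Proof that $|\nabla\Phi(\zeta)|\le6\Vc(\zeta)$.\\
By the Ward identity for $G_\zeta$,
\begin{equation}\label{eq:Phi}
\Phi(\zeta)=2\tr\big(|\mu|^2\Gamma\Im G_\zeta\big)-2\sum_n\tr\big(\mu_n\Gamma G_\zeta\,\mu_n\Gamma G_\zeta^*\big).
\end{equation}
As $\partial_\zeta G_\zeta=-G_\zeta hG_\zeta$, we find
\[\partial_\zeta\Phi=\sum_n\tr\big(S_{n,\zeta}S_{n,\zeta}^\top\,(i+2\Gamma^{1/2}G_\zeta^*\Gamma^{1/2})\big),\]
and the claim follows from~\eqref{eq:ward}.

\step2 Approximate superharmonicity: at $v=\alpha\xi_j$,
\begin{equation}\label{eq:super}
\triangle_\zeta\Phi(v-i\e)\le\frac{16\,(\Vc_j\Vc_j^\perp)^{1/2}}{\max(\e,\eta)}.
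\end{equation}
The first term in~\eqref{eq:Phi} is harmonic. The operator $Z:=\Gamma^{1/2}G_\zeta hG_\zeta\Gamma^{1/2}$ has a symmetric kernel, so that
\[\triangle_\zeta\Phi=-8\sum_nq(\mu_nZ),\qquad q(X):=\iint X(x,y)\overline{X(y,x)}\,dx\,dy.\]
The real quadratic form $q$ is bounded by $\|X\|_\HS^2$. It is nonnegative on rank-one kernels, because $q(b\otimes b')=|\int b\,\overline{b'}|^2$.

By~\eqref{eq:contr}, we can write $\mu_nZ=S_{n,v}T$ with $T:=(1-i\e K)^{-1}h^{1/2}G_\zeta\Gamma^{1/2}$. By~\eqref{eq:ward},
\[\|T\|^2\le\|h^{1/2}G_\zeta h^{1/2}\|\le1/\max(\e,\eta).\]
Let $P$ be the orthogonal projection onto the function $h^{1/2}$. Then $S_{n,v}PT$ has rank at most one, whence
\[q(\mu_nZ)\ge-2\,\|S_{n,v}\|_\HS\,\|S_{n,v}(1-P)\|_\HS\,\|T\|^2.\]
Since $\sum_n\|S_{n,v}(1-P)\|_\HS^2=\Vc_j^\perp$, this proves~\eqref{eq:super}.

\step3 Averaging.\\
Let $F(\e):=\E_j\Phi(\alpha\xi_j-i\e)$. Then
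\[F'(0)=F'(\delta)-\int_0^\delta\E_j[\triangle_\zeta\Phi]\,d\e+\int_0^\delta\E_j[\partial_v^2\Phi]\,d\e.\]
Step~1 gives $|F'(\delta)|\le6\,\E_j\Vc_j^\delta$. By Step~2, the first integral is at most $CL\,\E_j(\Vc_j\Vc_j^\perp)^{1/2}$. In the second we integrate by parts in $\xi_j$. By Step~1, \eqref{eq:contr}, and Lemma~\ref{lem:crude}(iii) for the boundary terms at $\pm L$, its modulus is at most
\[C\delta\alpha^{-1}\big(L\,\E_j\Vc_j+e^{-L^2/2}\eta^{-6}\big)\le CL^{-3}\,\E_j\Vc_j+\eta.\]
We conclude by~\eqref{eq:label} and Young's inequality.
\end{proof}

The terms with $\Vc_j$, $\Vc_j^\perp$, $\Nc_j$ will be harmless. The term $\Vc_j^\delta$ has no small prefactor, and the next two sections serve to control it.

\section{Far-field waves and spectral averaging}\label{sec:far}

\subsection{Reminder on local estimates}
If $(-\triangle+q)\psi=F$, then Caccioppoli's inequality bounds $\nabla\psi$ in $L^2$ on a smaller set. When $F$ is bounded, interior regularity bounds $\psi$ and $\nabla\psi$ in $L^\infty$. The constants are polynomial in $\|q\|_\infty$, and these bounds extend to Hilbert-valued $\psi$. For a real Lipschitz weight $\rho$ we have the Agmon identity
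\begin{equation}\label{eq:agmon}
\|\nabla(\rho\psi)\|^2+\int\Re q\,|\rho\psi|^2=\Re\langle\rho^2\psi,F\rangle+\|\psi\nabla\rho\|^2.
\end{equation}
If $q$ is real, $F=0$, and $\psi>0$, then Harnack's inequality on balls of radius $(1+\|q\|_\infty)^{-1/2}$ gives $\sup\psi\le\exp(C(1+\|q\|_\infty)^{1/2})\inf\psi$ on connected compact subsets. See~\cite{GT}.

\subsection{Far-field waves}
Let $Y:=\Gamma^{1/2}|\mu-\mu(0)|\one_{\T\setminus B_{L^3}}$. For a passive potential $U'$, define
\[\Psi[U'](x):=G[U'](x,\cdot)\,Y\in L^2(\T),\qquad\Psi:=\Psi[U].\]
The weight $Y$ is the same for all $U'$. In $B_{L^3}$, the function $\Psi[U']$ solves the homogeneous equation with potential $U'$. If $\chi$ is a smooth cutoff supported in that ball, then for any two passive potentials,
\begin{equation}\label{eq:cut}
\Psi[U']=(1-\chi)\Psi[U'']-G[U']\Big([\triangle,\chi]+(1-\chi)(U'-U'')\Big)\Psi[U''].
\end{equation}

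\begin{lem}[Spectral averaging]\label{lem:avg}
Let $U'$ be passive with $|U'|\lesssim L$ and $\Gamma_{U'}\ge\eta$. Let $0\le g\le1$, and set $G_\tau:=G[U'+\tau g]$.
\begin{enumerate}[(i)]
\item For all $F$, we have $\int_{-2L}^{2L}\Im\langle g^{1/2}F,G_\tau g^{1/2}F\rangle\,d\tau\lesssim L^2\|F\|^2$.
\item If $g=1$ within distance $1$ of a ball $B\subset B_{L^3}$, then $\int_{-2L}^{2L}\tr(\one_B\Im G_\tau)\,d\tau\le L^C$.
\item For such $B$ and $0<\gamma<1$, all $\tau\in[-2L,2L]$ outside a set of measure $L^C\gamma$ satisfy
\[\|\one_BG_\tau\one_B\|\le\gamma^{-1},\qquad\|\Psi[U'+\tau g]\|_B\le2\|\Psi[U'+\tau g-i\gamma\one_B]\|_B.\]
\end{enumerate}
\end{lem}

\begin{proof}
The map $\tau\mapsto\Im G_\tau$ is nonnegative and harmonic on the closed lower half-plane. The Poisson representation gives $\int_{-2L}^{2L}\Im G_\tau\,d\tau\lesssim L^2\Im G_{-i}$. Then (i) follows from~\eqref{eq:ward}, and (ii) from Lemma~\ref{lem:crude}(iv).

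For (iii), let $G_\tau^\gamma:=G[U'+\tau g-i\gamma\one_B]$. By~\eqref{eq:ward}, $\gamma\|\one_BG_\tau^\gamma\one_B\|^2\le\tr(\one_B\Im G_\tau^\gamma)$. By (ii) and Markov's inequality, $\|\one_BG_\tau^\gamma\one_B\|\le(2\gamma)^{-1}$ outside a set of measure $L^C\gamma$. The resolvent identity then gives both bounds.
\end{proof}

We apply this with $g=\sum_{z\in I}\varphi_z$, where $|I|\le L^{10}$. The law of $(\omega_z)_{z\in I}$ is at most twice the Gaussian law, restricted to $[-L,L]^I$. Integrate first along the direction $(1,\dots,1)$, where the Gaussian density is $O(|I|^{1/2})$. This turns each statement of Lemma~\ref{lem:avg} into one about the expectation over $(\omega_z)_{z\in I}$, with an extra factor $L^C$.

\subsection{Screened amplitudes}
For $20\le r\le L^3/2$, let $g_r:=\sum_{|z|\le r}\varphi_z$. This function equals $1$ on $B_{r-2}$ and vanishes outside $B_{r+2}$. Set
\[U^r:=\begin{cases}-i&\text{in }B_{r-2},\\ U-\sum_{|z|\le r}(\omega_z+i)\varphi_z&\text{elsewhere},\end{cases}\qquad\qquad e_r:=\int g_r\,\|\Psi[U^r]\|^2.\]
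The random variable $e_r$ does not depend on the $\omega_z$ with $|z|\le r$, and it is independent of all the fields in $B_{r-2-R_1}$. Lemma~\ref{lem:crude}(iii) gives $e_r\le\eta^{-6}$.

\begin{lem}[Screening]\label{lem:screen}\mbox{}
\begin{enumerate}[(i)]
\item We have $e_r\lesssim L^2\int g_r\|\Psi\|^2$.
\item Let $\E_r$ denote expectation over the $\omega_z$ with $r-8<|z|\le r$. Let $W$ be supported in $B_{r-10}$ and independent of these variables, with $|W|\lesssim L$. Assume $\Gamma_{U+W}\ge\max(\eta,\gamma h)$, where $\gamma>0$ and $h\ge0$ is supported in $B_{r-10}$. Then
\[\gamma\,\E_r\int h\,\|\Psi[U+W]\|^2\le L^Ce_r.\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $|U-U^r|\lesssim Lg_r$ and $\Gamma_{U^r}\ge g_r$. Item (i) follows from the resolvent identity and~\eqref{eq:ward}.

For (ii), let $g:=\sum_{r-8<|z|\le r}\varphi_z$, which equals $g_r$ outside $B_{r-6}$. Apply~\eqref{eq:cut} with $U'=U+W$, $U''=U^r$, and a cutoff $\chi$ equal to $1$ on $B_{r-5}$ and supported in $B_{r-4}$. On the support of $h$ this gives $\Psi[U']=-G[U']g^{1/2}F$, where $\|F\|^2\lesssim L^2e_r$ by Caccioppoli's inequality. By~\eqref{eq:ward},
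\[\gamma\int h\|\Psi[U']\|^2\le\Im\langle g^{1/2}F,G[U']g^{1/2}F\rangle.\]
When the annulus variables are all shifted by $\tau$, the function $F$ becomes $F+\tau F'$, with $\|F'\|^2\le e_r$. The right side is a nonnegative quadratic form in $F$, so we may apply Lemma~\ref{lem:avg}(i) to $F$ and $F'$ separately.
\end{proof}

\subsection{Regular points}
Let $R\ge100$ be a constant depending only on $d$, fixed in Section~\ref{sec:cavity}, and let $R_2:=R+R_1+100$. Given $C_*$, call $z\in\Z^d$ \emph{regular} if the following hold, with $B^*:=B_{R+10}(z)$:
\begin{enumerate}[(R1)]
\item in $B^*$, the field $V^\circ$ and the variables $\omega,\beta$ are bounded by $\ell$, and the variables $\xi$ are bounded by $L/2$;
\item $\|\one_{B^*}G\one_{B^*}\|\le L^{C_*}$;
\item $\|\Psi\|_{B^*}\le L^{C_*}\|\Psi\|_{B_2(z)}$.
\end{enumerate}

\begin{lem}[Regular points carry the amplitude]\label{lem:regular}
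There is a constant $C_*$ such that
\[\E\,e_{R_2}\le1+L^{C_*}\sum_{|z|\le L^3/2}\E\big[\|\Psi\|_{B_2(z)}^2\one_{z\text{ regular}}\big].\]
\end{lem}

\begin{proof}
Let $J:=\lceil30L\rceil$. For $1\le k\le J^2$, write $e_{(k)}:=e_{kR_2}$ and $\bar e_k:=\E\,e_{(k)}$. We may assume $\bar e_1\ge1$.

\step1 Choice of a radius.\\
Let $n$ maximize $\bar e_k\exp(-k/J)$. Since $\bar e_k\le\eta^{-6}$, we have $n\le1+6LJ$, hence $n+J\le J^2$. Moreover,
\begin{equation}\label{eq:max}
\bar e_1\le\bar e_n,\qquad\bar e_k\le3\bar e_n\quad\text{for }n\le k\le n+J.
\end{equation}
Either $e_{(k)}\le2e_{(k+1)}$ for some $k\in[n,n+J)$, or $e_{(n+J)}\le2^{-J}\eta^{-6}\le\eta^{10}$. For $k>n$, Lemma~\ref{lem:screen}(ii) with $U+W=U^{nR_2}$ gives $\E_{kR_2}e_{(n)}\le L^Ce_{(k)}$. The variables averaged here affect neither $e_{(k)}$ nor $e_{(k+1)}$. Therefore
\[\bar e_n\le L^C\sum_{k=n}^{n+J-1}\E\big[e_{(k)}\one_{e_{(k)}\le2e_{(k+1)}}\big]+L^C\eta^{10},\]
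and we can fix $k\in[n,n+J)$ such that
\begin{equation}\label{eq:k}
\E\big[e_{(k)}\one_{e_{(k)}\le2e_{(k+1)}}\big]\ge L^{-C}\bar e_n.
\end{equation}

\step2 Removal of bad events.\\
Let $B:=B_{kR_2+R+10}$ and $\gamma:=L^{-C'}$. Consider the following events:
\begin{enumerate}[(a)]
\item $e_{(k+1)}>\gamma^{-1}e_{(k)}$;
\item $\|\one_BG\one_B\|>\gamma^{-1}$, or $\|\Psi\|_B>2\|\Psi[U-i\gamma\one_B]\|_B$;
\item $\|\Psi[U-i\gamma\one_B]\|_B^2>\gamma^{-2}e_{(k+1)}$;
\item (R1) fails for some $|z|\le kR_2$.
\end{enumerate}
Event (a) contributes at most $\gamma\bar e_{k+1}$ to the left side of~\eqref{eq:k}. Conditionally on $e_{(k+1)}$, event (b) has probability at most $L^C\gamma$ by Lemma~\ref{lem:avg}(iii), and so does event (c) by Lemma~\ref{lem:screen}(ii) and Markov's inequality. Event (d) is independent of $e_{(k+1)}$ and has probability at most $L^Ce^{-c\ell^2}$. As $e_{(k)}\le2e_{(k+1)}$ in~\eqref{eq:k}, the four events together contribute at most $L^C(\gamma+e^{-c\ell^2})\bar e_{k+1}$. By~\eqref{eq:max}, for $C'$ large this is less than half of the right side of~\eqref{eq:k}.

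By Lemma~\ref{lem:screen}(i), some $|z|\le kR_2$ satisfies $\|\Psi\|_{B_2(z)}^2\ge L^{-C}e_{(k)}$. Outside (a)--(d) we also have $\|\Psi\|_B^2\le4\gamma^{-3}e_{(k)}$, so this point is regular if $C_*$ is large. The claim follows from~\eqref{eq:max} and~\eqref{eq:k}.
\end{proof}

\section{Resonant cavities}\label{sec:cavity}

Let $\mathcal Z:=\{z\in\Z^d:8\le|z|\le18\}$. We say that $z$ carries a \emph{cavity} on the event
\[\Mc_z:=\big\{\beta_{z+z'}\in[M,2M]\text{ for all }z'\in\mathcal Z\big\},\qquad p:=\p[\Mc_z]\ge e^{-CM^2}.\]
The function $\sum_{z'\in\mathcal Z}\varphi_{z'}$ equals $1$ on $\{10\le|x|\le16\}$ and vanishes outside $\{6<|x|<20\}$. A wave crossing this barrier is attenuated by a factor $e^{-c\sqrt M}$. We show that resonances make up for the attenuation on average, up to the much smaller loss $\Lambda$.

\begin{prop}[Cavities couple to the far field]\label{prop:cavity}
For $|z|\le L^3/2$,
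\[\E\big[\|\Psi\|_{B_2(z)}^2\one_{z\text{ regular}}\big]\le\Lambda\,\E\big[\|\Psi\|_{B_2(z)}^2\,\big|\,\Mc_z\big].\]
\end{prop}

We use Cartan's lemma in the following form~\cite[Chapter~I, Theorem~11]{Le}. If $F$ is holomorphic on $\{|\tau|\le6r\}$ with $F(0)=1$ and $|F|\le e^b$, and if $0<\epsilon<1$, then $|F|\ge\exp(-Cb\log\frac2\epsilon)$ on $\{|\tau|\le r\}$, outside a union of discs whose radii sum to at most $\epsilon r$.

\begin{proof}
Center all balls and profiles at $z$. Fix a configuration in which $z$ is regular, and let $X:=\|\Psi\|_{B_2}$, which we may assume positive. We modify the configuration in stages: we raise a moderate barrier of height $m$ on a large ball, insert the cavity, dig a well in it, and finally move one variable $\xi_j$.

Fix arbitrary new values $\beta'_{z'}\in[M,2M]$ for $z'\in\mathcal Z$, and let $\Gamma'$ be the resulting absorption. It differs from $\Gamma$ only in $B_R$, and by at most $e^{-M}$. In particular $Y$ is unchanged. We write
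\[O:=B_R\setminus B_{21},\qquad A_n:=\{25-n\le|x|\le24+n\},\quad1\le n\le4.\]

\step1 The moderate barrier.\\
Let $g:=g_{R+4}$ and $U^{\rm f}:=V+\tau g-i\Gamma'$. We claim that for $\tau$ in a subset of $[m,m+1]$ of measure at least $\frac12$,
\begin{equation}\label{eq:filled}
\|\one_{B_R}G[U^{\rm f}]\one_{B_R}\|\le L^C,\qquad\|\Psi[U^{\rm f}]\|_{B_2}\ge e^{-\ell^{14}}X,\qquad\|\Psi[U^{\rm f}]\|_{B_R}\le e^{\ell^{14}}X.
\end{equation}

We first show that $K:=g^{1/2}Gg^{1/2}$ is close to an operator of small rank. Let $b:=\ell^{-4}$ and $k:=\lceil\ell^2\rceil$. Let $F$ be supported in $B_{R+6}$, and suppose that $\psi:=GF$ has mean zero on each cube of the grid $b\Z^d$ contained in $B_{R+8}$. This imposes $O(\ell^{12})$ linear conditions on $F$. By (R1) and the inequalities of Poincar\'e and Caccioppoli, for $R+6\le r\le R+7$,
\[\|\psi\|_{B_r}\le Cb(k+\sqrt\ell)\|\psi\|_{B_{r+1/k}}+Cb\|F\|\le\tfrac12\|\psi\|_{B_{r+1/k}}+Cb\|F\|.\]
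Iterating $k$ times and using (R2), we get $\|\psi\|_{B_{R+6}}\lesssim b\|F\|$. Hence $K=K_1+K_2$, where $K_1$ has rank $O(\ell^{12})$ and norm at most $L^C$, and $\|K_2\|\lesssim\ell^{-4}$.

For complex $\tau$ with $|\tau|\le12m$, define
\[D(\tau):=\det\big(1+\tau(1+\tau K_2)^{-1}K_1\big).\]
Both $D(\tau)$ and $D(\tau)(1+\tau K)^{-1}$ are holomorphic and bounded by $e^{C\ell^{13}}$, and $D(0)=1$. For real $\tau$,
\[g^{1/2}\Psi[U+\tau g]=(1+\tau K)^{-1}g^{1/2}\Psi.\]
Apply Cartan's lemma to $D(\tau)$ and to
\[X^{-2}D(\tau)\,\big\langle\one_{B_2}\Psi,(1+\tau K)^{-1}g^{1/2}\Psi\big\rangle,\]
which equals $1$ at $\tau=0$ and is bounded by $e^{C\ell^{13}}$ thanks to (R3). Outside a set of $\tau\in[m,m+1]$ of measure $\frac14$, both are at least $e^{-C\ell^{13}\log\ell}$ in modulus. This gives the last two bounds in~\eqref{eq:filled} for $U+\tau g$, with room to spare. The first bound holds outside another set of measure $\frac14$, by Lemma~\ref{lem:avg}(iii). Replacing $\Gamma$ by $\Gamma'$ is then a negligible perturbation, and the claim follows. We fix such a $\tau$. By (R1),
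\[\tfrac m2\le\Re U^{\rm f}-E\le2m\qquad\text{in }B_R.\]

\step2 The cavity with Dirichlet conditions.\\
For $\sigma\ge0$, set
\[U^{\rm c}:=U^{\rm f}+\sum_{z'\in\mathcal Z}(\beta'_{z'}-\beta_{z'})\varphi_{z'}-\sigma\varphi_0,\]
which equals $U^{\rm f}$ outside $B_{20}$. Let $H_\sigma$ be the Dirichlet realization of $-\triangle+\Re U^{\rm c}-E$ in $B_R$. We have $H_0\ge\frac m2$, and $H_\sigma$ stops being positive at some $\sigma_0\lesssim m$. The norm $\|\one_OH_\sigma^{-1}\one_O\|$ is nondecreasing on $[0,\sigma_0)$. It is at most $\frac2m$ at $\sigma=0$, and it diverges at $\sigma_0$ because the ground state is positive. Let $\sigma_1<\sigma_0$ be a point where it equals $\frac4m$. Then
\begin{equation}\label{eq:form}
H_\sigma\ge\tfrac m4\one_O\qquad\text{for }0\le\sigma\le\sigma_1.
\end{equation}
Let $u:=H_\sigma^{-1}\varphi_0>0$ and $u_*(\sigma):=\min_{A_4}u$. We claim that
\begin{equation}\label{eq:u}
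\sup_Ou\le e^{C_0\sqrt m}u_*,\qquad\int_0^{\sigma_1}u_*(\sigma)^2\,d\sigma\ge e^{-C\sqrt m},
\end{equation}
where $C_0$ depends only on $d$.

By the maximum principle, $\sup_Ou$ is attained on $\partial B_{21}$. The first bound then follows from Harnack's inequality in the connected annulus $\{20<|x|<29\}$, where the potential is at most $2m$. We now fix $R:=\max(100,10(C_0+1))$.

For the second bound, $\partial_\sigma H_\sigma^{-1}=H_\sigma^{-1}\varphi_0H_\sigma^{-1}$ yields
\[\tfrac2m\le\int_0^{\sigma_1}\|\varphi_0^{1/2}H_\sigma^{-1}\one_O\|^2\,d\sigma.\]
For $y\in O$, the kernel $H_\sigma^{-1}(\cdot,y)$ is a positive solution in $B_6$, where the potential is $O(m)$. Harnack's inequality bounds it on $B_2$ by $e^{C\sqrt m}u(y)$. The integrand is thus at most $e^{C\sqrt m}u_*^2$, and~\eqref{eq:u} is proved.

We also need two rough bounds. The potential in $B_R$ is $O(M)$, so comparison with $-\triangle+CM$ gives $u_*\ge e^{-C\sqrt M}$. Harnack's inequality for the ground state, together with~\eqref{eq:form}, gives $\|H_\sigma^{-1}\|\le e^{C\sqrt M}$. Hence $u':=(H_\sigma-i\Gamma')^{-1}\varphi_0$ satisfies
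\begin{equation}\label{eq:uprime}
\|u'-u\|\le e^{-M/2}u_*.
\end{equation}
In Steps 3 and 4 we fix $\sigma\in[0,\sigma_1]$ and write $G^{\rm c}:=G[U^{\rm c}]$, $\Psi^{\rm c}:=\Psi[U^{\rm c}]$.

\step3 The wave emitted by the cavity.\\
We claim that $\widetilde u:=G^{\rm c}\varphi_0$ satisfies
\begin{equation}\label{eq:emitted}
|\widetilde u-u|\le\tfrac12u_*\quad\text{on }A_3,\qquad\text{and that}\qquad\|\one_OG^{\rm c}\one_O\|\le L^C.
\end{equation}
Let $F$ be supported in $O$, and set $\psi:=G^{\rm c}F$. Take the weight $\rho:=\exp(-\frac14\sqrt m\,(|x|-\frac R2)_+)$, cut off in $B_R\setminus B_{R-1}$. By~\eqref{eq:agmon} and~\eqref{eq:form},
\[\|\psi\|_{O\cap B_{R/2}}\lesssim\|\rho F\|+e^{-R\sqrt m/10}\|\psi\|_O.\]
Let $\chi$ equal $1$ on $B_{24}$ and be supported in $B_{25}$. Then $(1-\chi)\psi=G[U^{\rm f}]\big((1-\chi)F+[\triangle,\chi]\psi\big)$, so~\eqref{eq:filled} gives
\[\|\psi\|_{B_R\setminus B_{25}}\le L^C\big(\|F\|+\|\psi\|_{A_2}\big).\]
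Combining these two inequalities, we obtain $\|\psi\|_O\le L^C\|F\|$, which is the second claim. We also obtain
\begin{equation}\label{eq:decay}
\|\psi\|_{A_4}\le L^Ce^{-R\sqrt m/10}\|F\|\qquad\text{if $F$ is supported in }B_R\setminus B_{R-2}.
\end{equation}
Now let $\chi'$ equal $1$ on $B_{R-2}$ and be supported in $B_{R-1}$. We have $\widetilde u=\chi'u'+G^{\rm c}[\triangle,\chi']u'$. By~\eqref{eq:u}, \eqref{eq:uprime}, \eqref{eq:decay}, and the choice of $R$,
\[\|\widetilde u-u\|_{A_4}\le L^Ce^{-\sqrt m}u_*.\]
On $A_4$, the difference $\widetilde u-u$ solves the equation with potential $U^{\rm c}$ and source $i\Gamma'u$. Interior regularity gives the first claim in~\eqref{eq:emitted}.

\step4 The far-field wave enters the cavity.\\
Apply~\eqref{eq:cut} with the cutoff $\chi$ to the pair $U^{\rm f},U^{\rm c}$, in both orders. By~\eqref{eq:filled} and~\eqref{eq:emitted},
\[\|\Psi^{\rm c}\|_{A_2}\ge e^{-2\ell^{14}}X,\qquad\|\Psi^{\rm c}\|_O+\sup_{A_3}\|\nabla\Psi^{\rm c}\|\le e^{2\ell^{14}}X.\]
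Choose $x_*\in A_2$ with $\|\Psi^{\rm c}(x_*)\|\gtrsim e^{-2\ell^{14}}X$, and an index $j$ with $h_j(x_*)>0$. Since $a\le e^{-\ell^{15}}$, the oscillation of $\Psi^{\rm c}$ on the support of $h_j$ is negligible compared with $\|\Psi^{\rm c}(x_*)\|$. On this support, \eqref{eq:emitted} gives $\Re\widetilde u\ge u/2$ and $|\widetilde u|\le2u$. Hence
\begin{equation}\label{eq:overlap}
\Big\|\int h_j\,\widetilde u\,\Psi^{\rm c}\Big\|\gtrsim a^de^{-2\ell^{14}}u_*X.
\end{equation}
Increase $\xi_j$ by $a^{d+1}$. This adds $\e h_j$ to the potential, with $\e:=\alpha a^{d+1}$. Let $\Psi^{{\rm c},j}$ be the new far-field wave. The resolvent identity and the symmetry of $G^{\rm c}$ give
\[\int\varphi_0\,(\Psi^{\rm c}-\Psi^{{\rm c},j})=\e\int h_j\,\widetilde u\,\Psi^{{\rm c},j},\qquad\|\Psi^{{\rm c},j}-\Psi^{\rm c}\|_O\le\e L^C\|\Psi^{\rm c}\|_O.\]
In view of~\eqref{eq:u} and the size of $\e$, the bound~\eqref{eq:overlap} also holds for $\Psi^{{\rm c},j}$. We conclude that
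\begin{equation}\label{eq:enter}
\|\Psi^{\rm c}\|_{B_2}^2+\|\Psi^{{\rm c},j}\|_{B_2}^2\ge e^{-3\ell^{16A}}u_*(\sigma)^2X^2.
\end{equation}

\step5 Conclusion.\\
Integrate~\eqref{eq:enter} in $\sigma$ and $\tau$, and use~\eqref{eq:u}. For every choice of $\beta'$,
\[X^2\one_{z\text{ regular}}\le e^{4\ell^{16A}}\,\one_{\text{(R1)}}\int_m^{m+1}\int_0^{Cm}\Big(\|\Psi^{\rm c}\|_{B_2}^2+\sum_{x_j\in A_4}\|\Psi^{{\rm c},j}\|_{B_2}^2\Big)d\sigma\,d\tau.\]
Sample $\beta'$ independently from the law conditioned on $\Mc_z$, and take expectations. For fixed $\tau,\sigma,j$, each wave on the right is the far-field wave of a configuration with a cavity at $z$. In this configuration, a bounded number of the variables $\omega$ have been shifted by $O(m)$, and at most one variable $\xi$ by $a^{d+1}$. Under (R1), these shifts stay within $[-L,L]$ and change the density by a factor at most $e^{Cm^2}$. There are $O(a^{-d})$ indices $j$, so the total loss is less than $\Lambda$.
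\end{proof}

\section{Proof of Proposition~\ref{prop:step}}\label{sec:concl}

Let $\Gamma_0$ be admissible at level $L$. The proof has four steps.

\step1 The new absorption.\\
Choose a deterministic Lipschitz function $w_0\ge0$, supported in $B_{17}$, such that
\[w_0=1\ \text{ on }B_2,\qquad\theta\le w_0\le1\ \text{ on }B_{16},\qquad w_0\le\theta\ \text{ outside }B_3,\]
and $|\nabla w_0|\le L(w_0+p\theta)$. This is possible because $\log\frac1{p\theta}\lesssim M^2\ll L$. Set
\[w:=p\theta+\sum_z\one_{\Mc_z}w_0(\cdot-z),\qquad\widetilde w:=\sum_jw(x_j)h_j.\]
Then $p\theta\le w\lesssim1$, $|\nabla w|\lesssim Lw$, and $\widetilde w\simeq w$. For $0\le s\le s_1:=e^{-2M}$, the absorption $\Gamma_s:=\Gamma_0+s\widetilde w$ satisfies~\eqref{eq:standing}. Moreover,
\[e^{-M^{5/2}}\le\Gamma_{s_1}\le e^{-M},\]
so $\Gamma':=\Gamma_{s_1}$ is admissible at level $M^{5/2}=L'$.

Let $\Ac_s$ be the mean transport energy per unit volume of the truncated field with absorption $\Gamma=\Gamma_s$. Define
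\[\Bc_s:=\E\int_Qw(x)\int_\T\Gamma(y)|G(x,y)|^2|\mu(x)-\mu(y)|^2\,dy\,dx,\qquad\text{so that}\quad\Bc_s\lesssim\frac{\Ac_s}{s+\eta}.\]
Since $w$ does not depend on $\xi$, stationarity and Lemma~\ref{lem:mono} give
\begin{equation}\label{eq:deriv}
\partial_s\Ac_s\ge-C\sum_{x_j\in Q}\E\Big[w(x_j)\big(\Vc_j^\delta+L^{-3}\Vc_j+L^5\Vc_j^\perp+\Nc_j\big)\Big]-1.
\end{equation}

For $|x|\le\frac34L^3$ and $y$ in the support of $Y$, we have $|\mu(y)-\mu(0)|\simeq|\mu(y)-\mu(x)|$. By stationarity, it follows that
\begin{equation}\label{eq:B}
\E\int_{B_{20}(z)}w\,\|\Psi\|^2\lesssim\Bc_s\qquad\text{for }|z|\le L^3/2.
\end{equation}
On $\Mc_z$ we have $w\ge1$ in $B_2(z)$ and $w\ge\theta$ in $B_{16}(z)$. Combining~\eqref{eq:B} with Lemma~\ref{lem:regular} and Proposition~\ref{prop:cavity}, we get
\begin{equation}\label{eq:lower}
p\,\E\,e_{R_2}\le1+L^C\Lambda\,\Bc_s,\qquad p\,\theta\,\E\big[\|\Psi\|_{B_{16}}^2\,\big|\,\Mc_0\big]\lesssim\Bc_s.
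\end{equation}

\step2 The last three terms in~\eqref{eq:deriv}.\\
Lemma~\ref{lem:avg}(ii) gives
\begin{equation}\label{eq:near}
\sum_{|x_j|\le20}\E[\Nc_j\,|\,\beta]\le L^C.
\end{equation}
Split the $y$-integrals in $\Vc_j$ and $\Vc_j^\perp$ according to whether $y\in B_{L^3}$. For $x_j\in Q$, using Poincar\'e's inequality in the second case, we find
\[\Vc_j\lesssim\int h_j\|\Psi\|^2+L^6\Nc_j,\qquad\Vc_j^\perp\lesssim a^2\|\nabla\Psi\|^2_{B_{2a}(x_j)}+L^6\Nc_j.\]
Since $|U|\lesssim L$ and $|\nabla w|\lesssim Lw$, Caccioppoli's inequality with the weight $w$ yields
\[\int_{B_3}w\|\nabla\Psi\|^2\lesssim L^2\int_{B_4}w\|\Psi\|^2.\]
By~\eqref{eq:B} and~\eqref{eq:near}, the three terms contribute at most $C(L^{-3}+L^7a^2)\Bc_s+L^C$.

\step3 The term $\Vc_j^\delta$: we show that
\begin{equation}\label{eq:delta}
\sum_{x_j\in Q}\E\big[w(x_j)\Vc_j^\delta\big]\le L^{-3}\Bc_s+L^C.
\end{equation}
By stationarity, the left side equals
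\[p\theta\sum_{x_j\in Q}\E\,\Vc_j^\delta+p\sum_jw_0(x_j)\,\E[\Vc_j^\delta\,|\,\Mc_0].\]
Set $D_j:=\int h_j\|\Psi[U-i\delta h_j]\|^2$. For $|x_j|\le17$, \eqref{eq:contr} gives
\[\Vc_j^\delta\lesssim D_j+L^6\Nc_j,\qquad D_j\le\int h_j\|\Psi\|^2.\]
The terms $\Nc_j$ are handled by~\eqref{eq:near}. Lemma~\ref{lem:screen}(ii) gives $\E_{R_2}D_j\le L^C\delta^{-1}e_{R_2}$, and $e_{R_2}$ is independent of the fields in $B_{20}$. Hence, for every event $\Oc'$ determined by these fields,
\begin{equation}\label{eq:generic}
\sum_{|x_j|\le17}\E[D_j\one_{\Oc'}]\le\Lambda\,\p[\Oc']\,\E\,e_{R_2}.
\end{equation}
The uniform part of the weight, and the indices with $|x_j|\ge3$, therefore contribute at most $Cp\theta\Lambda\,\E\,e_{R_2}$.

It remains to treat the interior of the cavity, $|x_j|<3$. Let $\Oc$ be the event that $V-E\ge M/2$ on $\{10\le|x|\le16\}$ and that the Dirichlet realization of $-\triangle+V$ in $B_{14}$ has no eigenvalue within $\theta$ of $E$. Given $\Mc_0$, the first condition fails with probability $O(e^{-cM^2})$. A common shift of the variables $\omega_z$ with $|z|\le18$ translates the Dirichlet spectrum, and at most $L^C$ eigenvalues lie below $CL$. So the second condition fails with probability at most $L^C\theta$. By~\eqref{eq:generic}, the complement of $\Oc$ contributes at most $L^Cp\theta\Lambda\,\E\,e_{R_2}$.

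On $\Oc$, the Agmon identity~\eqref{eq:agmon} shows that
\[\|\Psi\|_{B_{13}\setminus B_{12}}+\|\nabla\Psi\|_{B_{13}\setminus B_{12}}\le e^{-c\sqrt M}\|\Psi\|_{B_{16}}.\]
Since $\Gamma\le\theta/2$, the Dirichlet resolvent in $B_{14}$ with potential $U$ has norm at most $2/\theta$. Cutting off $\Psi$ in $B_{13}\setminus B_{12}$, we obtain
\[\sum_{|x_j|<3}D_j\le\|\Psi\|_{B_4}^2\lesssim\theta^{-2}e^{-c\sqrt M}\|\Psi\|_{B_{16}}^2\le\theta^2\|\Psi\|_{B_{16}}^2.\]
Altogether, the left side of~\eqref{eq:delta} is at most
\[L^C+L^Cp\theta\Lambda\,\E\,e_{R_2}+Cp\theta^2\,\E\big[\|\Psi\|_{B_{16}}^2\,\big|\,\Mc_0\big].\]
By~\eqref{eq:lower}, this is at most $L^C+L^C\Lambda^2\theta\,\Bc_s$, and~\eqref{eq:delta} follows from the choice of $\theta$.

\step4 Conclusion.\\
We have shown that
\[\partial_s\Ac_s\ge-\frac{C}{L^3(s+\eta)}\,\Ac_s-L^C\qquad\text{for }0\le s\le s_1.\]
As $\int_0^{s_1}(s+\eta)^{-1}ds\le L$, Gr\"onwall's inequality gives
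\[\Ac_0\le e^{C/L^2}\big(\Ac_{s_1}+L^Ce^{-2M}\big).\]
Removing the truncation at both ends by~\eqref{eq:trunc} proves Proposition~\ref{prop:step}.\qed

\appendix
\section{Crude resolvent bounds}

\begin{lem}\label{lem:crude}
Let $U=V-i\Gamma$ be passive on $\T$, with $\eta\le\Gamma\le3$, and let $G=G[U]$. In (ii)--(iv), $\eta=e^{-L}$ with $L$ large.
\begin{enumerate}[(i)]
\item We have $\Ec(U)\lesssim\eta^{-4}\|1+|V|\|_{L^4}^4$.
\item If $\widetilde V$ is real and $|\widetilde V|\lesssim L$, then
\[\big|\Ec(U)^{1/2}-\Ec(\widetilde V-i\Gamma)^{1/2}\big|\lesssim L^2\eta^{-3}\|V-\widetilde V\|_{L^4}\|1+|V|\|_{L^4}.\]
\item If $|V|\lesssim L$ and $B$ is a ball of radius at most $L^3$ centered at $x_0$, then
\[\big\|\one_BG\,|\mu-\mu(x_0)|\big\|_\HS\le\eta^{-3}.\]
\item If moreover $\Gamma\ge1$ within distance $1$ of $B$, then $\tr(\one_B\Im G)\le L^C$.
\end{enumerate}
Items (iii) and (iv) remain true if the bound $\Gamma\le3$ is replaced by $\Gamma\lesssim L$.
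\end{lem}

\begin{proof}
Let $G_0:=(1-\triangle)^{-1}$ and $D_n:=[\triangle,\mu_n]$. Then
\[G=G_0+G_0(1+E-U)G,\qquad[\mu_n,G]=-GD_nG.\]
Since $d\le3$, the Kato--Seiler--Simon inequality~\cite[Theorem~4.1]{Si2}, whose proof applies on $\T$, gives $\|G_0^{1/2}F\|_{\mathfrak S_4}\lesssim\|F\|_{L^4}$. Hence
\[\|G\|_{\mathfrak S_4}+\|D_nG\|_{\mathfrak S_4}+\|GD_n\|_{\mathfrak S_4}\lesssim\eta^{-1}\|1+|V|\|_{L^4}.\]
As $\Ec(U)=\sum_n\|\Gamma^{1/2}GD_nG\,\Gamma^{1/2}\|_\HS^2$, item (i) follows from H\"older's inequality.

For (ii), let $\widetilde G:=G[\widetilde V-i\Gamma]$. We have $\|(1-\triangle)\widetilde G\|\lesssim L/\eta$, so that $\|G-\widetilde G\|_{\mathfrak S_4}\lesssim L\eta^{-2}\|V-\widetilde V\|_{L^4}$. It remains to write
\[GD_nG-\widetilde GD_n\widetilde G=(G-\widetilde G)D_nG+\widetilde GD_n(G-\widetilde G).\]

For (iii), we have $\|\one_BG_0\|_\HS\le L^C$, so both $\|\one_BG\|_\HS$ and $\|D_nG\|$ are at most $L^C/\eta$. Commuting $\mu_n-\mu_n(x_0)$ through $G$ gives the bound $L^C\eta^{-2}$.

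For (iv), let $\chi$ be a cutoff equal to $1$ within distance $\frac12$ of $B$ and supported where $\Gamma\ge1$. Then
\[\one_BG=\one_BG_0\chi+\one_BG_0\big(\chi(1+E-U)-[\triangle,\chi]\big)G.\]
The operators $\one_BG_0$ and $\one_BG_0[\triangle,\chi]$ have Hilbert--Schmidt norm at most $L^C$. By~\eqref{eq:ward}, $\|\one_{\operatorname{supp}\chi}G\,\Gamma^{1/2}\|\le1$. Therefore $\tr(\one_B\Im G)=\|\one_BG\,\Gamma^{1/2}\|_\HS^2\le L^C$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~H. Schenker, and G.~Stolz. Moment analysis for localization in random Schr\"odinger operators. \emph{Invent. Math.}, 163:343--413, 2006.
\bibitem{An} P.~W. Anderson. Absence of diffusion in certain random lattices. \emph{Phys. Rev.}, 109:1492--1505, 1958.
\bibitem{AK} J.~Asch and A.~Knauf. Motion in periodic potentials. \emph{Nonlinearity}, 11:175--200, 1998.
\bibitem{BDH} A.~Black, R.~Drogin, and F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.
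\bibitem{Bo} J.~Bourgain. An approach to Wegner's estimate using subharmonicity. \emph{J. Stat. Phys.}, 134:969--978, 2009.
\bibitem{Bu} M.~B\"uttiker. Role of quantum coherence in series resistors. \emph{Phys. Rev. B}, 33:3020--3026, 1986.
\bibitem{CH} J.-M. Combes and P.~D. Hislop. Localization for some continuous, random Hamiltonians in $d$-dimensions. \emph{J. Funct. Anal.}, 124:149--180, 1994.
\bibitem{DGS} M.~Duerinckx, A.~Gloria, and C.~Shirley. Approximate normal forms via Floquet--Bloch theory: Nehoro\v sev stability for linear waves in quasiperiodic media. arXiv:1809.07106.
\bibitem{DS} M.~Duerinckx and C.~Shirley. A new spectral analysis of stationary random Schr\"odinger operators. arXiv:2004.12025.
\bibitem{ESY} L.~Erd\H os, M.~Salmhofer, and H.-T. Yau. Quantum diffusion of the random Schr\"odinger evolution in the scaling limit. \emph{Acta Math.}, 200:211--277, 2008.
\bibitem{EY} L.~Erd\H os and H.-T. Yau. Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.}, 53:667--735, 2000.
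\bibitem{FL} W.~G. Faris and R.~B. Lavine. Commutators and self-adjointness of Hamiltonian operators. \emph{Comm. Math. Phys.}, 35:39--48, 1974.
\bibitem{FLM} W.~Fischer, H.~Leschke, and P.~M\"uller. Spectral localization by Gaussian random potentials in multi-dimensional continuous space. \emph{J. Stat. Phys.}, 101:935--985, 2000.
\bibitem{FSPB} H.~F\"orster, P.~Samuelsson, S.~Pilgram, and M.~B\"uttiker. Voltage and dephasing probes: a full counting statistics discussion. arXiv:cond-mat/0609544.
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. \emph{Comm. Math. Phys.}, 88:151--184, 1983.
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.
\bibitem{He} F.~Hern\'andez. Quantum diffusion via an approximate semigroup property. \emph{Probab. Math. Phys.}, 5, 2024.
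\bibitem{KLSS} Yu.~Karpeshina, Y.-R. Lee, R.~Shterenberg, and G.~Stolz. Ballistic transport for the Schr\"odinger operator with limit-periodic or quasi-periodic potential in dimension two. \emph{Comm. Math. Phys.}, 354:85--113, 2017.
\bibitem{Le} B.~Ja. Levin. \emph{Distribution of zeros of entire functions}. American Mathematical Society, 1980.
\bibitem{OA1} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math, 2026.
\bibitem{OA2} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math, 2026.
\bibitem{RS} C.~Radin and B.~Simon. Invariant domains for the time-dependent Schr\"odinger equation. \emph{J. Differential Equations}, 29:289--296, 1978.
\bibitem{Si1} B.~Simon. Schr\"odinger operators in the twenty-first century. In \emph{Mathematical physics 2000}, pages 283--288. Imperial College Press, 2000.
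\bibitem{Si2} B.~Simon. \emph{Trace ideals and their applications}. American Mathematical Society, second edition, 2005.
\bibitem{Sp} H.~Spohn. Derivation of the transport equation for electrons moving through random impurities. \emph{J. Stat. Phys.}, 17:385--412, 1977.
\end{thebibliography}

\end{document}
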